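\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{propos}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Int}{\mathop{\rm int}\nolimits}
\newcommand{\Lk}{\mathop{\rm link}\nolimits}
\newcommand{\bH}{\overline{H}}

\title[Branched coverings with a fixed branch set]{Construction of branched coverings with a fixed branch set and universal aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
For every $n\ge2$ we construct a finite union of codimension~$2$ spheres in~$S^n$, with normal crossings, over which every closed stably parallelizable $n$-manifold is a branched covering with branching indices at most~$2$. For $n=3$ this is Thurston's theorem on universal links. We deduce a uniformization theorem. There is a single group, acting properly and cocompactly on a CAT(0) space homeomorphic to~$\R^n$, whose subgroups of finite index have among their quotient spaces all closed connected stably parallelizable $n$-manifolds. This answers, for nonpositive curvature and for this class of manifolds, a question of Gromov, Panov and Petrunin. A second application concerns Steenrod's problem. There is a single closed negatively curved $n$-manifold whose finite coverings realize, with no multiplicity, every $n$-dimensional mod~$2$ homology class of every space.
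\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A smooth manifold is {\it stably parallelizable} if its tangent bundle becomes trivial after adding a trivial bundle. Closed submanifolds $B_1,\ldots,B_s$ of codimension~$2$ in a manifold~$Q$ are {\it in general position} if, at each point, the conormal planes of those passing through the point are linearly independent. Let $B$ be their union, and let $m\ge2$. A smooth mapping $M\to Q$ of closed $n$-manifolds is a {\it covering branched over~$B$ with index~$m$} if near each point it is either a diffeomorphism or has the form
\begin{equation}\label{model}
(\xi,\zeta)\mapsto(\xi,\zeta^m),\qquad \xi\in\R^{n-2},\ \zeta\in\C,
\end{equation}
in coordinates in which one of the~$B_i$ is given by $\zeta=0$. The number of sheets is not restricted. Manifolds are smooth unless stated otherwise, and coverings need not be connected.

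Alexander~\cite{Ale} represented every closed oriented triangulated manifold as a branched covering of the sphere. His coverings are very singular: the germ at a vertex records the whole link of the vertex, which may be an arbitrarily complicated sphere. One may ask whether a fixed branch set and the simplest local model are enough.

\begin{question}\label{q1}
Is there a finite set of codimension~$2$ submanifolds of~$S^n$ in general position over which all closed oriented $n$-manifolds are branched coverings?
\end{question}

For $n=2$ three points suffice. For $n=3$ the answer is Thurston's theorem on the existence of universal links~\cite{Thu}; see also~\cite{HLM}. Piergallini and Zuddas~\cite{PZ} found a universal surface in the $4$-ball for $4$-dimensional $2$-handlebodies. We know of no such result in higher dimensions. Our main construction answers Question~\ref{q1} in all dimensions for stably parallelizable manifolds.

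\begin{theorem}\label{T1}
For every $n\ge2$ there is a finite union $B\subset S^n$ of smoothly embedded $(n-2)$-spheres in general position such that every closed stably parallelizable $n$-manifold is a covering of~$S^n$ branched over~$B$ with index~$2$.
\end{theorem}

The theorem applies to all closed orientable $3$-manifolds, so it contains Thurston's theorem. It also applies to all exotic spheres and compact Lie groups, and to representatives of all elements of the stable homotopy groups of spheres.

Gromov asked whether every closed smooth $n$-manifold is the quotient of the hyperbolic space~$\mathbb H^n$ by a discrete group of isometries. Panov and Petrunin~\cite[\S2]{PP} proposed a stronger form of this question.

\begin{question}\label{q2}
Is there one cocompact discrete group~$\Gamma$ of isometries of\/~$\mathbb H^n$ such that every closed connected $n$-manifold is the quotient of\/~$\mathbb H^n$ by a subgroup of finite index in~$\Gamma$?
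\end{question}

For orientable $3$-manifolds such a group was found by Hilden, Lozano, Montesinos and Whitten~\cite{HLMW}. Panov and Petrunin point out that Vinberg's theorem on reflection groups suggests a negative answer for large~$n$, already for the sphere. We show that the answer is positive for all stably parallelizable manifolds once constant curvature is replaced by nonpositive curvature.

\begin{theorem}\label{T2}
For every $n\ge2$ there are a closed connected nonpositively curved cubical $n$-manifold~$U$ and an isometric action on it of a finite elementary Abelian $2$-group~$A$ with the following property. Every closed stably parallelizable $n$-manifold is homeomorphic to $\widehat U/A$ for some finite covering $\widehat U\to U$ to which the action lifts.

Consequently, there are a \textnormal{CAT(0)} cube complex~$X$ homeomorphic to~$\R^n$ and a group~$\Gamma$ acting on~$X$ properly and cocompactly by isometries such that every closed connected stably parallelizable $n$-manifold is homeomorphic to~$X/\Gamma'$ for some subgroup $\Gamma'\subset\Gamma$ of finite index.
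\end{theorem}

Theorem~\ref{T2} should be compared with Gaifullin's work on Steenrod's problem. In~\cite{Gai1} he glued manifolds with prescribed links of vertices and used them to realize a multiple~$rz$ of any integral homology class~$z$ as the image of a manifold. In~\cite{Gai2,Gai3} he showed that this manifold can always be taken among the finite coverings of one fixed aspherical manifold. In other words, these coverings map with nonzero degree onto all closed oriented manifolds. In Theorem~\ref{T2} the mapping is the quotient by a fixed finite group, so the target manifold itself is recovered.

Gaifullin's method gives no control of~$r$, and hence says nothing about mod~$2$ homology. On the other hand, by Thom's theorem~\cite{Tho}, mod~$2$ classes are realizable by manifolds with no multiplicity at all. Our third result combines the two statements.

\begin{theorem}\label{T3}
For every $n\ge2$ there is a closed connected Riemannian $n$-manifold~$W$ of negative sectional curvature with the following property. For every topological space~$R$ and every $z\in H_n(R;\Z_2)$ there are a finite covering $\widehat W\to W$ and a mapping $\widehat W\to R$ that takes the fundamental class to~$z$.
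\end{theorem}

In particular, every closed $n$-manifold, orientable or not, receives a mapping of odd degree from a finite covering of~$W$. For orientable $3$-manifolds, Liu and Sun~\cite{LS} obtained mappings of degree one from finite coverings of any closed hyperbolic $3$-manifold.

The main construction is given in \S\ref{S2}. It has three steps. First we cut all manifolds into tiles of finitely many types by rounding to a lattice. (A similar rounding is used by Manin and Weinberger~\cite{MW}. Finite lists of local models for $3$-manifolds go back to Cooper and Thurston~\cite{CT}.) Then we apply the wrinkling theorem of Eliashberg and Mishachev~\cite{EM97} once for each type of tile. Finally we turn each wrinkle into a branching. As in Alexander's argument, this is done by replacing a piece mapped with the wrong orientation by the complement of its image in the sphere.

In \S\ref{S3} we prove Theorem~\ref{T2}. We use a twisted form of Gromov's hyperbolization by products with an interval~\cite{Gro,DJ}, written in the language of involutions from~\cite{Gai1}. The twist makes the original manifold a finite quotient of the hyperbolized one.

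In \S\ref{S4} we prove Theorem~\ref{T3}. The additional ingredient is the theory of Brown--Gitler spectra~\cite{BG,Goe,Lan}. Its relation to the normal bundles of manifolds was discovered by Brown and Peterson~\cite{BP}; see also~\cite{Coh}.

We do not know whether Theorems~\ref{T1} and~\ref{T2} can be extended to all closed oriented manifolds, and we make no claim about constant curvature. The set~$B$ is finite, but the proof does not describe it explicitly.

\section{Main construction}\label{S2}

\subsection{Basic definitions}
Fix integers $n,m\ge2$, a closed connected $n$-manifold~$Q$, and an embedding $Q\subset\R^L$, where $L=2n+2$. A mapping $\varphi:M\to Q$ of an $n$-manifold is {\it tangential} if the bundles $TM$ and~$\varphi^*TQ$ are stably isomorphic.

\begin{definition}
A {\it formal mapping} of an $n$-manifold~$V$ to~$Q$ is a fibrewise isomorphism $\Psi:TV\oplus\R^L\to TQ\oplus\R^L$. We denote by $\varphi:V\to Q$ the smooth mapping that it covers. We say that $\Psi$ is {\it holonomic} on an open set if $\Psi=d\varphi\oplus\id$ there. In this case $\varphi$ is a local diffeomorphism on that set.
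\end{definition}

We need two $h$-principles. The first is a form of the Smale--Hirsch theorem.

\begin{propos}\label{hirsch}
Let $Z\subset V$ be a submanifold of positive codimension that is closed as a subset. Suppose that $\Psi$ is holonomic near $Z\setminus Z_0$, where $Z_0$ is compact. Then $\Psi$ can be changed inside a compact subset of~$V$ so that it becomes holonomic near~$Z$. The change in~$\varphi$ can be made arbitrarily $C^0$-small.
\end{propos}
\begin{proof}
The pair $(\GL_{n+L},\GL_n)$ is $(n-1)$-connected and $\dim Z<n$. Hence, near~$Z$, we can deform $\Psi$ to $F\oplus\id$, where $F:TV\to TQ$ is a fibrewise isomorphism covering~$\varphi$. The relative $C^0$-dense $h$-principle for immersions holds near any polyhedron of positive codimension~\cite[\S7.2]{EM02}. It deforms $F$, near~$Z$, to the differential of a local diffeomorphism. Both homotopies are constant near the complement of a compact subset of~$Z$. It remains to cut them off in a thin neighbourhood of~$Z$.
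\end{proof}

Write points of~$\R^n$ as $(y,z)\in\R^{n-1}\times\R$, and put $S^n=\R^n\cup\{\infty\}$. Let $D_r$ be the closed ball of radius~$r$ about the origin. The {\it standard wrinkle} is the mapping
$$
w(y,z)=\bigl(y,\ z^3+3(|y|^2-1)z\bigr).
$$
A smooth mapping $f:P\to S^n$ of a compact $n$-manifold is {\it wrinkled} if it is a local diffeomorphism outside finitely many disjoint discs $\alpha_j(D_1)\subset\Int P$, and $f\alpha_j=\beta_jw$ near~$D_1$. Here $\alpha_j$ and~$\beta_j$ are embeddings of neighbourhoods of~$D_1$ and~$w(D_1)$ into $P$ and~$S^n$ respectively.

\begin{theorem}[Eliashberg--Mishachev {\cite[Theorem~1.5A]{EM97}}]\label{EM}
Let $P$ be a compact $n$-manifold, and let $TP\to TS^n$ be a fibrewise isomorphism that coincides near~$\partial P$ with the differential of a mapping~$\varphi$. Then there is a wrinkled mapping $P\to S^n$ equal to~$\varphi$ near~$\partial P$.
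\end{theorem}

We shall also use the disc theorem of Palais~\cite{Pal}: a smooth embedding of a standard disc $D\subset S^n$ into~$S^n$ extends to a diffeomorphism of~$S^n$.

\subsection{Results}
We write $M^+$ for any manifold obtained from~$M$ by replacing finitely many disjoint discs with copies of the complement of an open disc in~$Q$. Thus $M^+$ is a connected sum of~$M$ with copies of~$Q$.

\begin{theorem}\label{main}
There are embedded $(n-2)$-spheres $B_1,\ldots,B_s\subset Q$ in general position with the following properties.

\textnormal{1)} Each $B_i$ is the zero set of a smooth function $u_i:Q\to\C$ for which $0$ is a regular value.

\textnormal{2)} For every closed $n$-manifold~$M$ with a tangential mapping to~$Q$ there is a covering $M^+\to Q$ branched over $B=B_1\cup\ldots\cup B_s$ with index~$m$. If $Q=S^n$, one can take $M^+=M$.
\end{theorem}

Theorem~\ref{T1} is the case $Q=S^n$, $m=2$. The proof of Theorem~\ref{main} occupies the rest of this section.

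Cover $Q$ by finitely many open sets diffeomorphic to~$\R^n$, which we call {\it charts}. For $Q=S^n$ take two stereographic charts. Choose $\delta>0$ so that every subset of~$Q$ of diameter less than~$3\delta$ lies in a chart.

\subsection{Families of finite type}
We consider pairs $(M,\Psi)$, where $M\subset\R^L$ is a closed $n$-dimensional submanifold and $\Psi$ is a formal mapping of~$M$ to~$Q$.

\begin{definition}
A family of such pairs has {\it finite type} if their restrictions to the cubes $v+(-1,1)^L$, $v\in\Z^L$, fall into finitely many classes up to translation by~$\Z^L$. A family is {\it complete} if every closed $n$-manifold with a tangential mapping to~$Q$ is diffeomorphic to one of its manifolds.
\end{definition}

In a family of finite type, the restrictions to the lattice translates of any fixed bounded set also fall into finitely many classes. In particular, translating all pairs by the same real vector preserves finite type. Below, {\it faces} are the closed faces of the unit cubes of the lattice~$\Z^L$.

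\begin{propos}\label{finite}
There is a complete family of finite type such that, for each of its pairs, $M$ is transversal to all faces and $\varphi(M\cap C)$ has diameter less than~$\delta$ for every unit cube~$C$.
\end{propos}
\begin{proof}
Let $E=\{(q,e)\in Q\times\R^L: e\perp T_qQ\}\subset\R^{2L}$ be the normal bundle~$\nu_Q$. Let $\rho$ be a smooth retraction of a neighbourhood of~$E$ onto~$E$. Choose a smooth function~$b$ supported in $(-2,2)^L$ such that
\begin{equation}\label{spline}
\sum_{v\in\Z^L}a(v)\,b(p-v)=a(p)\qquad\text{for every affine function }a.
\end{equation}
For example, take the product over all coordinates of the function $\max(0,1-|t|)$ convolved with an even mollifier. Fix $\varepsilon>0$, small in terms of $Q$, $\rho$, $b$ and~$\delta$ only.

Let $\varphi_0:M_0\to Q$ be a smooth tangential mapping. Embed $M_0$ in~$\R^L$. Its normal bundle is stably isomorphic to $\varphi_0^*\nu_Q$ and has rank greater than~$n$. Hence there is an isometric isomorphism $\psi:\nu_{M_0}\to\varphi_0^*\nu_Q$. For large~$\lambda$, define a mapping~$h$ of the $6\sqrt L$-neighbourhood of~$\lambda M_0$ to~$E$ by
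$$
h(\lambda x+e)=(\varphi_0(x),\psi_xe),\qquad x\in M_0,\ e\perp T_xM_0.
$$
Let $a_x$ be the affine mapping $p\mapsto(\varphi_0(x),\psi_x\pi_x(p-\lambda x))$, where $\pi_x$ is the orthogonal projection onto the normal space at~$x$. Its image lies in~$E$. On the ball of radius~$6\sqrt L$ about~$\lambda x$, the $C^1$-distance between $h$ and~$a_x$ tends to zero as $\lambda\to\infty$, uniformly in~$x$. Take $\lambda$ so large that this distance is less than~$\varepsilon$.

Let $h_v$ be a point of $\varepsilon\Z^{2L}$ nearest to~$h(v)$. On the $4\sqrt L$-neighbourhood~$\mathcal N$ of~$\lambda M_0$ put
$$
\tilde h(p)=\rho\Bigl(\sum_{v\in\Z^L}h_v\,b(p-v)\Bigr).
$$
By~\eqref{spline}, on the ball of radius~$4\sqrt L$ about~$\lambda x$ the $C^1$-distance between $\tilde h$ and~$a_x$ is $O(\varepsilon)$. The constant does not depend on~$M_0$. The mapping~$a_x$ takes the normal disc at~$\lambda x$ isometrically into a fibre of~$E$. Therefore, for $\varepsilon$ small enough, each normal disc of~$\mathcal N$ contains exactly one point that $\tilde h$ takes to the zero section. This point is at distance less than~$1$ from the centre, and there the restriction of~$\tilde h$ to the disc is transversal to the zero section.

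Thus $M=\tilde h^{-1}(Q\times\{0\})$ is a submanifold diffeomorphic to~$M_0$. Put $\varphi=\tilde h|_M$. The differential of~$\tilde h$ identifies $\nu_M$ with $\varphi^*\nu_Q$, and we obtain a formal mapping
$$
\Psi:\ TM\oplus\R^L=TM\oplus\varphi^*\nu_Q\oplus\varphi^*TQ\cong TM\oplus\nu_M\oplus\varphi^*TQ=\varphi^*TQ\oplus\R^L.
$$
On the intersection of~$M$ with any cube of side~$1$, the mapping~$\varphi$ varies by $O(\varepsilon)$, which is less than~$\delta$.

A cube $v_0+(-1,1)^L$ that meets~$M$ lies in~$\mathcal N$. The restriction of $(M,\Psi)$ to it is determined by the points~$h_v$ with $v-v_0\in(-3,3)^L$. These points belong to $\varepsilon\Z^{2L}$ and to a bounded set that does not depend on~$M_0$. Hence, as $M_0$ varies, we obtain a complete family of finite type.

Finally, apply Sard's theorem to the finitely many local pieces. It shows that, after translation by one generic vector, all manifolds of the family are transversal to all faces.
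\end{proof}

\subsection{Deformation near the walls}
By the {\it walls} we mean the union of all faces of dimension less than~$L$.

\begin{propos}\label{walls}
There is a complete family~$\F$ of finite type such that, for each of its pairs, $\Psi$ is holonomic near the walls and $\varphi(M\cap C)$ lies in a chart for every unit cube~$C$.
\end{propos}
\begin{proof}
We start with the family of Proposition~\ref{finite} and change only the formal mappings. We make them holonomic near the $k$-dimensional faces successively for $k=0,1,\ldots,L-1$.

For a $k$-face~$\sigma$, let $O_\sigma$ be the open star of its barycentre in the barycentric subdivision of the cubical lattice. For fixed~$k$ these sets are pairwise disjoint, and $O_\sigma$ meets the $k$-skeleton exactly in~$\Int\sigma$. Put $V=M\cap O_\sigma$ and $Z=M\cap\Int\sigma$. By transversality, $Z$ is a submanifold of positive codimension, and it is closed in~$V$. By induction, $\Psi$ is holonomic near $M\cap\partial\sigma$. So Proposition~\ref{hirsch} applies. It changes $\Psi$ inside a compact subset of~$V$, moving $\varphi$ by less than~$\delta/L$.

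Up to translation there are only finitely many triples $(V,Z,\Psi|_V)$. We choose the change once for each of them and use it at all its occurrences. The new restriction to a cube is then determined by the old restriction to a larger cube. Hence the family keeps finite type. After all $L$ steps the diameter of $\varphi(M\cap C)$ is less than~$3\delta$.
\end{proof}

\subsection{Replacing a wrinkle by a branching}
\begin{definition}
A smooth mapping~$g$ of a compact $n$-manifold~$P$ to~$Q$ (or to~$S^n$) is {\it elementary} if it is a local diffeomorphism outside finitely many disjoint $(n-2)$-spheres $S_j\subset\Int P$ such that

1) $g$ embeds each~$S_j$ and has the form~\eqref{model} at its points;

2) each $g(S_j)$ is the zero set of a complex-valued function on the target for which $0$ is a regular value.

The spheres $g(S_j)$ are called the {\it branch spheres} of~$g$.
\end{definition}

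\begin{propos}\label{convert}
For every $r>1$ there is an elementary mapping $D_r\to S^n$ equal to~$w$ near~$\partial D_r$.
\end{propos}
\begin{proof}
Denote the coordinates in the target by $(y,t)$. Put
$$
\Sigma=\{|y|=1,\ t=0\},\qquad \Delta=\{|y|<1,\ t=0\}.
$$
Stereographic projection identifies $S^n$ with the unit sphere in $\R^{n-1}\times\C$ so that $\Sigma=\{\zeta=0\}$. The $m$-fold cyclic covering of~$S^n$ branched along~$\Sigma$ is
$$
\pi:\widehat S=\{|\xi|^2+|\zeta|^{2m}=1\}\to S^n,\qquad \pi(\xi,\zeta)=(\xi,\zeta^m).
$$
The hypersurface~$\widehat S$ is star-shaped, so it is diffeomorphic to~$S^n$. Over $S^n\setminus\overline\Delta$ the covering has $m$ sheets. Number them by residues modulo~$m$ so that crossing~$\Delta$ downwards leads from sheet~$j$ to sheet~$j+1$.

We first make $w$ the identity near infinity. Choose a smooth function $a(y,z)$ that is even in~$z$, equals $3(|y|^2+z^2-1)$ on~$D_{r+1}$, is positive outside~$D_1$, equals~$1$ outside a compact set, and satisfies $\int_0^\infty(a-1)\,dz=0$ for all~$y$. The last condition is achieved by subtracting the value of this integral multiplied by a low and wide even bump function of~$z$, supported far from the origin. Put
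$$
w'(y,z)=\bigl(y,\tau(y,z)\bigr),\qquad \tau(y,z)=\int_0^za(y,z')\,dz'.
$$
Then $w'$ is a smooth mapping $S^n\to S^n$. It equals~$w$ on~$D_{r+1}$ and is a local diffeomorphism outside~$D_1$.

We claim that $w'|_{S^n\setminus D_1}$ lifts to an embedding into $\widehat S\setminus\pi^{-1}(\Sigma)$. The ellipsoid $z^2+3|y|^2=3$ meets $S^n\setminus D_1$ in two open caps, an upper one and a lower one. Each cap is mapped bijectively onto~$\Delta$. The caps cut $S^n\setminus D_1$ into the exterior~$G_0$ of the ellipsoid and two parts $G_+$ and~$G_-$ inside it, on which $z>0$ and $z<0$ respectively. Since $\tau$ increases with~$z$ outside~$D_1$, we have the following.

1) $w'$ maps $G_0$ bijectively onto $S^n\setminus\overline\Delta$, and $\tau$ has the sign of~$z$ there.

2) $w'$ maps $G_+$ injectively into $\{t<0\}$, and $G_-$ injectively into $\{t>0\}$.

Lift $G_0$, $G_+$ and~$G_-$ to the sheets $0$, $1$ and~$-1$ respectively. When a point passes from~$G_0$ to~$G_+$, its image crosses~$\Delta$ downwards. When it passes from~$G_0$ to~$G_-$, its image crosses~$\Delta$ upwards. So the lift extends continuously over the caps, and takes them to the two different preimages of~$\Delta$ adjacent to sheet~$0$. The lift~$\hat w$ is injective by 1) and~2). It is a local diffeomorphism, so the claim follows.

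Take $1<r'<r$. By the disc theorem, the restriction of~$\hat w$ to the disc $S^n\setminus\Int D_{r'}$ extends to a diffeomorphism $e:S^n\to\widehat S$. The sphere $e^{-1}\pi^{-1}(\Sigma)$ lies in~$\Int D_{r'}$. Hence $\pi e|_{D_r}$ is the required mapping.
\end{proof}

\begin{propos}\label{move}
Let $g$ be an elementary mapping with branch spheres $B_j=g(S_j)$. Let $\theta_j$ be diffeomorphisms of the target sufficiently close to the identity. Then there is an elementary mapping with branch spheres $\theta_j(B_j)$ that is equal to~$g$ near~$\partial P$.
\end{propos}
\begin{proof}
Choose functions $\chi_j:P\to[0,1]$ with disjoint supports in~$\Int P$, equal to~$1$ near~$S_j$. Join the identity to~$\theta_j$ by a small isotopy~$\theta_{j,t}$. On the support of~$\chi_j$ replace $g(x)$ by $\theta_{j,\chi_j(x)}(g(x))$. On the support of~$d\chi_j$ this is a $C^1$-small change of a local diffeomorphism. Near all other points it is the composition of~$g$ with a diffeomorphism.
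\end{proof}

\subsection{Extension over a tile}
\begin{propos}\label{tile}
Let $P$ be a compact $n$-manifold, and let $\Psi$ be a formal mapping of~$P$ to a chart of~$Q$ that is holonomic near~$\partial P$. Then there is an elementary mapping $P^+\to Q$ equal to~$\varphi$ near the boundary. If $Q=S^n$, one can take $P^+=P$.
\end{propos}
\begin{proof}
Identify the chart with $\R^n\subset S^n$. Then $\Psi$ is a trivialization of $TP\oplus\R^L$. The pair $(\GL_{n+L},\GL_{n+1})$ is $n$-connected. Hence there is a trivialization $\Psi_1:TP\oplus\R\to\R^{n+1}$ equal to $d\varphi\oplus1$ near~$\partial P$.

Let $\gamma(x)\in\R^{n+1}$ be the unit normal to the hyperplane $\Psi_1(T_xP)$ that points to the side of $\Psi_1(0,1)$. Then $\Psi_1$ restricts to a fibrewise isomorphism $TP\to TS^n$ covering~$\gamma$. Near~$\partial P$ the mapping~$\gamma$ is constant. In the stereographic coordinates centred at its value, the isomorphism has there the form $v\mapsto(0,d\varphi(v))\in T\R^n$. Replace it there by $v\mapsto(\chi\varphi,d\varphi(v))$, where $\chi$ is a cut-off function equal to~$1$ in a smaller neighbourhood of~$\partial P$. Now Theorem~\ref{EM} gives a wrinkled mapping $f:P\to S^n$ equal to~$\varphi$ near~$\partial P$.

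Consider a wrinkle $f\alpha_j=\beta_jw$. The set
$$
w(D_1)=\{|y|\le1,\ |t|\le2(1-|y|^2)^{3/2}\}
$$
is star-shaped, so it has arbitrarily small neighbourhoods that are standard discs. By the disc theorem we may assume that $\beta_j$ is a diffeomorphism of~$S^n$. Choose $r>1$ close to~$1$, and replace $f$ on~$\alpha_j(D_r)$ by $\beta_jg_r\alpha_j^{-1}$, where $g_r$ is given by Proposition~\ref{convert}. Doing this for all~$j$, we obtain an elementary mapping $g:P\to S^n$. By Proposition~\ref{move} we may assume that its branch spheres miss~$\infty$.

If $Q=S^n$, we are done. In general, take $c$ so large that the disc $D'=S^n\setminus\Int D_c$ misses the branch spheres and~$g(\partial P)$. Then $g^{-1}(D')$ is a finite union of disjoint discs, each mapped diffeomorphically onto~$D'$. We have $D_c\subset\R^n\subset Q$. Replace each of these discs by a copy of $Q\setminus\Int D_c$, mapped to~$Q$ by the inclusion. This gives a mapping $P^+\to Q$. The functions defining the branch spheres do not vanish on~$D'$. So they can be made equal to nonzero constants near~$D'$ and then extended to~$Q$. Thus the new mapping is elementary.
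\end{proof}

\subsection{Construction of the set $B$}
We now prove Theorem~\ref{main}. Let $\F$ be the family of Proposition~\ref{walls}. A {\it tile} is the restriction of a pair $(M,\Psi)\in\F$ to an open unit cube. Up to translation there are finitely many tiles.

On each tile, $\Psi$ is holonomic outside a compact set. For each translation class, choose a compact $n$-dimensional submanifold~$P$ of the tile that contains this set in its interior. Then choose an elementary mapping $g_P:P^+\to Q$ as in Proposition~\ref{tile}. Let $B_1,\ldots,B_s$ be all branch spheres of these finitely many mappings.

Take finitely many vector fields that span every tangent space of~$Q$, and consider the flows of their linear combinations. By parametric transversality, generic small diffeomorphisms $\theta_1,\ldots,\theta_s$ of this kind bring the spheres into general position. By Proposition~\ref{move} we may therefore assume that the~$B_i$ are in general position. Property~1) holds because the mappings~$g_P$ are elementary.

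Let $(M,\Psi)\in\F$. In each tile of~$M$ replace $P$ by~$P^+$ and $\varphi$ by~$g_P$. Outside these pieces $\varphi$ is a local diffeomorphism. Hence we obtain a covering $M^+\to Q$ branched over~$B$ with index~$m$. Since $\F$ is complete, Theorem~\ref{main} is proved. \qed

\section{Quotients of an aspherical manifold}\label{S3}

\subsection{Regular branched coverings}
Keep the notation of Theorem~\ref{main}, and put
$$
N=\{(x,\zeta_1,\ldots,\zeta_s)\in Q\times\C^s:\ \zeta_i^m=u_i(x),\ i=1,\ldots,s\}.
$$
By general position, $N$ is a closed smooth $n$-manifold. The group $G=\Z_m^s$ acts on it by multiplying the~$\zeta_i$ by roots of unity. The projection $q:N\to Q$ is the quotient mapping. The manifold~$N$ is connected, because the monodromies around the~$B_i$ generate~$G$.

\begin{propos}\label{regular}
Let $g:M\to Q$ be a covering branched over~$B$ with index~$m$. Then there is a finite unbranched covering $M'\to N$ to which the action of~$G$ lifts, such that $M'/G$ is homeomorphic to~$M$. Over $M\setminus g^{-1}(B)$ the projection $M'\to M$ is an $m^s$-fold covering.
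\end{propos}
\begin{proof}
Let $M'$ be the space of germs, at points of~$N$, of continuous mappings $l$ to~$M$ such that $gl=q$.

Suppose that $x\in Q$ lies on exactly $k$ of the spheres~$B_i$. Using the corresponding functions~$u_i$ as some of the coordinates, choose a small product neighbourhood~$O$ of~$x$. Each component~$\widehat O$ of~$q^{-1}(O)$ is mapped to~$O$ by
$$
(\xi,\zeta_1,\ldots,\zeta_k)\mapsto(\xi,\zeta_1^m,\ldots,\zeta_k^m).
$$
Each component of $g^{-1}(O)$ is either a copy of~$O$ or the $m$-fold cyclic covering of~$O$ branched along one of the~$B_i$. There is exactly one lift of~$q|_{\widehat O}$ to a component of the first kind. There are exactly $m$ lifts to a component of the second kind, and they are permuted transitively by the stabilizer of~$\widehat O$ in~$G$.

At a point of $\widehat O\setminus q^{-1}(B)$ these lifts take each possible value exactly once. The set $q^{-1}(B)$ does not separate any connected open set. Hence each germ of a lift at a point of~$\widehat O$ comes from exactly one of these lifts. Thus $M'\to N$ is a finite covering.

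The group~$G$ acts on~$M'$ by composition. By the local description, the evaluation mapping $M'\to M$ is surjective and its fibres are the $G$-orbits. Over $M\setminus g^{-1}(B)$ the action is free.
\end{proof}

\subsection{A hyperbolization}
Let $K$ be a closed combinatorial $n$-manifold. Suppose that the vertices of each simplex are linearly ordered, compatibly with passing to faces. For a simplex~$\sigma$ of positive dimension, let $r_\sigma$ be the linear involution of~$\sigma$ that interchanges its two least vertices. We shall use the following property.
\begin{equation}\label{faces}
\text{For a face $\tau\subset\sigma$, the mapping $r_\sigma|_\tau$ either equals $r_\tau$ or preserves the order.}
\end{equation}
The first case occurs when $\tau$ contains both of the two least vertices of~$\sigma$, and the second occurs otherwise.

Let $\Fl(K)$ be the set of flags $\sigma_0\subset\sigma_1\subset\ldots\subset\sigma_n$, where $\dim\sigma_j=j$. For $j=1,\ldots,n$, let $\Phi_j$ be the involution of~$\Fl(K)$ that changes $\sigma_j$ and no other simplex. Define also the involutions
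$$
\iota_j(\sigma_0,\ldots,\sigma_n)=(r\sigma_0,\ldots,r\sigma_{j-1},\sigma_j,\ldots,\sigma_n),\qquad r=r_{\sigma_j}.
$$

\begin{propos}\label{commute}
If $i\ne j$, then $\iota_j$ commutes with~$\Phi_i$ and with~$\iota_i$.
\end{propos}
\begin{proof}
If $i>j$, then $\Phi_i$ involves only simplices that $\iota_j$ does not move. If $i<j$, then $\Phi_i$ acts inside~$\sigma_j$ and commutes with all automorphisms of~$\sigma_j$. For the second assertion we may assume that $i<j$. Put $r=r_{\sigma_j}$ and $\tau=\sigma_i$. We need the equality $r_{r\tau}\,r=r\,r_\tau$ on~$\tau$. It holds in both cases of~\eqref{faces}.
\end{proof}

Let $\varepsilon_1,\ldots,\varepsilon_n$ be the basis of~$\Z_2^n$. Put
$$
H(K)=\bigl(\Fl(K)\times\Z_2^n\times[0,1]^n\bigr)/\sim,
$$
where the equivalence relation is generated by
\begin{align*}
(u,a,\mathbf t)&\sim(\Phi_ju,\,a,\,\mathbf t)&&\text{if }t_j=0,\\
(u,a,\mathbf t)&\sim(\iota_ju,\,a+\varepsilon_j,\,\mathbf t)&&\text{if }t_j=1.
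\end{align*}
The group~$\Z_2^n$ acts on~$H(K)$ by translations of the second factor.

\begin{propos}\label{npc}
The space $H(K)$ is a closed piecewise-linear manifold with a nonpositively curved cubical structure. It is connected if $K$ is connected. An order-preserving simplicial covering $K_1\to K_2$ induces a $\Z_2^n$-equivariant cubical covering $H(K_1)\to H(K_2)$.
\end{propos}
\begin{proof}
We use the passage to large cubes from~\cite[Propositions~2.4 and~2.6]{Gai1}. By Proposition~\ref{commute}, the involutions $(u,a)\mapsto(\iota_ju,a+\varepsilon_j)$ generate a free action of~$\Z_2^n$. The $2^n$ small cubes of each orbit fit together into a large cube. The $j$th of these involutions commutes with~$\Phi_i$ for $i\ne j$. Hence the involutions~$\Phi_i$ glue the large cubes along whole facets.

The vertices of the large cubes are the points with $\mathbf t=0$. They correspond to pairs $(v,a)$, where $v=\sigma_0$ is a vertex of~$K$. The link of such a vertex is glued from the flags starting at~$v$ by means of the involutions~$\Phi_j$. So it is the barycentric subdivision of~$\Lk v$, which is a flag complex and a combinatorial sphere. Therefore $H(K)$ is a piecewise-linear manifold, and it is nonpositively curved by Gromov's link condition~\cite[II.5.20]{BH}.

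If $v$ is a vertex of a $j$-simplex~$\sigma$, then an edge joins $(v,a)$ to $(r_\sigma v,a+\varepsilon_j)$. Going around a triangle of~$K$ along edges with $j=1$ adds~$\varepsilon_1$ to~$a$. For $j\ge2$ we can add~$\varepsilon_j$ at a vertex fixed by~$r_\sigma$. This proves connectedness. Finally, an order-preserving covering commutes with all $\Phi_j$ and~$\iota_j$ and induces isomorphisms of the links of vertices.
\end{proof}

\subsection{The quotient of $H(K)$}
\begin{propos}\label{quotient}
There is a homeomorphism $H(K)/\Z_2^n\to|K|$ that commutes with all order-preserving automorphisms of~$K$.
\end{propos}
\begin{proof}
The space $\bH(K)=H(K)/\Z_2^n$ is the quotient of $\Fl(K)\times[0,1]^n$ obtained by applying $\Phi_j$ when $t_j=0$ and $\iota_j$ when $t_j=1$. For an ordered $k$-simplex~$\sigma$, define $\bH(\sigma)$ in the same way from the flags of~$\sigma$ and the cube~$[0,1]^k$, but with no identification for $t_k=0$. For $k=0$ it is a point.

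Consider a point $(u,\mathbf t)$. Let $k$ be the largest index with $t_k>0$, and put $k=0$ if there is none. The involutions $\Phi_{k+1},\ldots,\Phi_n$ change only the part of the flag above~$\sigma_k$. They permute the possible such parts transitively, since $\Lk\sigma_k$ is a sphere. The other identifications at this point change only the part of the flag below~$\sigma_k$. The same description applies to the spaces~$\bH(\sigma)$.

Hence, by extending flags arbitrarily and extending~$\mathbf t$ by zeros, we obtain embeddings $\bH(\tau)\subset\bH(\sigma)\subset\bH(K)$ for $\tau\subset\sigma$. The space~$\bH(K)$ is glued from the pieces~$\bH(\sigma)$ in the same way as $|K|$ is glued from its simplices. The subset $\partial\bH(\sigma)=\{t_k=0\}$ is the union of the~$\bH(\tau)$ over the proper faces~$\tau$ of~$\sigma$. The involution~$r_\sigma$ acts on the flags of~$\sigma$ as~$\iota_k$. By Proposition~\ref{commute} it acts on~$\bH(\sigma)$, and
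\begin{equation}\label{fold}
\bH(\sigma)=\bigl(\partial\bH(\sigma)\times[0,1]\bigr)/\bigl((x,1)\sim(r_\sigma x,1)\bigr).
\end{equation}

By induction on~$k$ we construct homeomorphisms $\bH(\sigma)\to\sigma$ that are compatible with faces and with order-preserving isomorphisms, and that commute with~$r_\sigma$. It suffices to treat one ordered $k$-simplex~$\sigma$ and to transfer the result to all others.

The homeomorphisms for the proper faces combine into a homeomorphism $\partial\bH(\sigma)\to\partial\sigma$. It commutes with~$r_\sigma$ by~\eqref{faces} and the induction hypothesis. Identify $\sigma$ with the unit ball in $\R^{k-1}\times\R$ so that $r_\sigma(y,z)=(y,-z)$. The mapping
$$
\bigl((y,z),t\bigr)\mapsto\bigl((1-t/2)\,y,\ (1-t)\,z\bigr)
$$
takes $\partial\sigma\times[0,1]$ onto~$\sigma$. For $t<1$ the images of the spheres $\partial\sigma\times\{t\}$ are strictly nested ellipsoids. For $t=1$ the sphere is folded onto a disc. So the only identifications are those in~\eqref{fold}, and we obtain the required homeomorphism.
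\end{proof}

\subsection{Proof of Theorem~\ref{T2}}
Take $Q=S^n$ and $m=2$, so that $G=\Z_2^s$. By Illman's theorem~\cite{Ill}, the manifold~$N$ has a $G$-invariant smooth triangulation. Let $K$ be its barycentric subdivision. Order the vertices of~$K$ by the dimensions of the corresponding simplices. Then $G$ preserves the order. Put
$$
U=H(K),\qquad A=G\times\Z_2^n.
$$
By Proposition~\ref{npc}, $U$ is a closed connected nonpositively curved manifold, and $A$ acts on it by isometries.

Let $M$ be a closed stably parallelizable $n$-manifold. Theorem~\ref{main} and Proposition~\ref{regular} give a $G$-equivariant covering $M'\to N$ with $M'/G\cong M$. Lift $K$ to an ordered triangulation~$K'$ of~$M'$. Then $\widehat U=H(K')$ is an $A$-equivariant finite covering of~$U$. By Proposition~\ref{quotient},
$$
\widehat U/A\cong|K'|/G\cong M.
$$

Let $X$ be the universal covering of~$U$. It is a CAT(0) cube complex and a piecewise-linear manifold. Hence it is homeomorphic to~$\R^n$ by Stone's theorem~\cite{Sto}. Let $\Gamma$ be the group of all lifts to~$X$ of elements of~$A$. If $M$ is connected, then $A$ permutes the components of~$\widehat U$ transitively. Regard $X$ as the universal covering of one component. The lifts to~$X$ of the stabilizer of this component form a subgroup $\Gamma'\subset\Gamma$ of finite index, and $X/\Gamma'\cong M$. \qed

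\section{Realization of cycles modulo $2$}\label{S4}

In this section all homology groups have coefficients in~$\Z_2$.

\subsection{A universal tangential structure}
We use the following properties of the dual Brown--Gitler spectrum~$T(n)$. The first is due to Brown and Gitler~\cite{BG}, and the second to Goerss~\cite{Goe} and Lannes~\cite{Lan}. They are stated in this form in~\cite[\S5]{Kuh}.

\begin{theorem}\label{BGL}
There are a finite spectrum~$T(n)$ and a class $\omega\in H_n(T(n))$ with the following properties.

\textnormal{1)} For every finite complex~$R$ and every $z\in H_n(R)$ there is a mapping $T(n)\to\Sigma^\infty R_+$ that takes $\omega$ to~$z$.

\textnormal{2)} $T(n)$ is a retract of a suspension spectrum.
\end{theorem}

For $n\ge2$ the integral homology of~$T(n)$ is a finite $2$-group. So it makes no difference here whether spectra are completed at~$2$.

\begin{propos}\label{univQ}
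There is a closed connected $n$-manifold~$Q$ with the following property. For every space~$R$ and every $z\in H_n(R)$ there are a closed $n$-manifold~$M$, a tangential mapping $M\to Q$, and a mapping $M\to R$ that takes $[M]$ to~$z$.
\end{propos}
\begin{proof}
Let $T(n)$ be a retract of~$\Sigma^\infty Y$. By Thom's theorem~\cite{Tho}, the image of~$\omega$ in~$H_n(Y)$ is realized by a closed manifold~$Q$. Composing with the retraction, we obtain a mapping $\kappa:\Sigma^\infty Q_+\to T(n)$ with $\kappa_*[Q]=\omega$. The suspension spectrum of the wedge of the components of~$Q$ is a summand of~$\Sigma^\infty Q_+$ carrying~$H_n(Q)$. The connected sum of the components maps onto this wedge. So we may assume that $Q$ is connected.

The class~$z$ comes from a finite complex, so we may assume that $R$ is one. Compose $\kappa$ with a mapping $T(n)\to\Sigma^\infty R_+$ that takes $\omega$ to~$z$. For large~$k$ the composite is represented by a mapping $f:Q_+\wedge S^k\to R_+\wedge S^k$. Near $f^{-1}(R\times\{0\})$, make the $\R^k$-coordinate of~$f$ smooth with regular value~$0$. Then
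$$
M=f^{-1}(R\times\{0\})\subset Q\times\R^k
$$
is a closed $n$-manifold with trivialized normal bundle. Hence the projection $M\to Q$ is tangential. Up to homotopy, $f$ is the collapse $Q_+\wedge S^k\to M_+\wedge S^k$ followed by the suspension of $f|_M:M\to R$. The collapse preserves the fundamental class. Therefore $(f|_M)_*[M]=z$.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}
Apply Theorem~\ref{main} to the manifold~$Q$ of Proposition~\ref{univQ}, with $m=3$. Let $N$ be the corresponding $\Z_3^s$-manifold from \S\ref{S3}.

Given $z\in H_n(R)$, choose $M$ by Proposition~\ref{univQ}. Theorem~\ref{main} gives a covering $M^+\to Q$ branched over~$B$ with index~$3$. There is a mapping $M^+\to M$ that is the identity outside the inserted pieces and maps each of them into the disc that it replaced. It takes $[M^+]$ to~$[M]$. Proposition~\ref{regular} gives a finite covering $M'\to N$ and a mapping $M'\to M^+$ that is generically $3^s$-to-one. Since $3^s$ is odd, the composite
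$$
M'\to M^+\to M\to R
$$
takes $[M']$ to~$z$. Thus the finite coverings of~$N$ realize all classes.

By Ontaneda's theorem~\cite{Ont}, there are a closed Riemannian $n$-manifold~$W$ of negative sectional curvature and a mapping $W\to N$ that is surjective on homology. Passing to a component, we may assume that $W$ is connected and that $[W]$ goes to~$[N]$. Let $\widehat W\to W$ be the pullback of the covering $M'\to N$. By naturality of the transfer, the mapping $\widehat W\to M'$ takes $[\widehat W]$ to~$[M']$. Hence the composite $\widehat W\to R$ realizes~$z$. \qed

\end{document}
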